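\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title[Permutation representations of small cancellation groups]{Strongly convergent permutation representations of small cancellation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

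\begin{document}

\begin{abstract}
We show that a generic group with $k$ generators and at most $k-2$ relators has finite permutation representations which, on the complement of the constants, converge strongly to the regular representation. This follows from a criterion for small cancellation groups, which also applies to quotients of free groups by high powers and to lattices in many hyperbolic buildings. The proof combines a random permutation model for cubulated hyperbolic groups with a random choice of cubulation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
For a group $\Gamma$ acting on a set $X$, let $\pi_X$ be the permutation representation on $\ell^2(X)$. If $X$ is finite, let $\pi_X^0$ be its restriction to the functions of mean zero. Following Magee \cite{Mag}, we say that $\Gamma$ is \emph{purely permutation field}, or PPermF, if there are finite $\Gamma$-sets $X_n$ such that
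\[
\lim_{n\to\infty}\norm{\pi^0_{X_n}(a)}=\norm{\lambda(a)}\qquad\text{for all }a\in\bC[\Gamma],
\]
where $\lambda$ is the regular representation. A finite $\Gamma$-set describes a finite cover of a space with fundamental group $\Gamma$, and $\pi_X^0$ carries the new spectrum of that cover. Thus the property asks for covers that are asymptotically optimal expanders for all operators at once.

Bordenave and Collins \cite{BC} proved that free groups are PPermF, extending Friedman's theorem on random regular graphs \cite{Fr}. Their result led to hyperbolic surfaces with near optimal spectral gap \cite{HM}. Louder and Magee \cite{LM} extended the property to limit groups by mapping them to free groups. Random permutation representations have since been analyzed for surface groups \cite{MPvH} and for free products of finite groups \cite{BJ}.

Much more is known for general unitary representations. Magee and Thomas \cite{MT} constructed strongly convergent ones for every virtually special group, and Gao, Kunnawalkam Elayavalli, Manzoor and Patchell \cite{GKMP} showed that these can be taken to have finite image. The route through right-angled Artin groups meets two obstacles in the permutation case. First, $\bF_2\times\bF_2\times\bF_2$ is not PPermF \cite{Mag}. Second, an action induced from a subgroup $\Gamma_0$ of finite index always contains the fixed representation $\pi^0_{\Gamma/\Gamma_0}$, which prevents strong convergence when $\Gamma$ is non-amenable and $\Gamma_0\neq\Gamma$.

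Finding strongly convergent permutation representations away from free groups is among the open problems discussed in \cite{Mag,vH}. Our goal is to do this for generic groups of deficiency at least two, in particular for generic one-relator groups on three or more generators. The latter are one-ended, with boundary a Menger curve or a Sierpi\'nski carpet \cite{KSS}. They therefore do not split over $\bZ$, and so they are not limit groups \cite{Sel}.

\subsection{Main results}
A \emph{$C'(\kappa)$ complex} is a simply connected, locally finite combinatorial $2$-complex with the following two properties. Each $2$-cell, or \emph{face}, $F$ is attached along an embedded cycle, whose length we denote by $|F|$. Distinct faces $F,F'$ are either disjoint or meet in a possibly degenerate arc of length $|F\cap F'|<\kappa|F|$. For $\kappa\le1/6$, the Cayley complex of a finite $C'(\kappa)$ presentation is an example, once faces with the same boundary are identified \cite{LS,Wi}. An action is \emph{geometric} if it is cellular, proper and cocompact. We allow torsion, subject to the condition
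\begin{equation}\label{eq:T}
\text{every nontrivial element of finite order has finite centralizer.}
\end{equation}

\begin{thm}\label{thm:main}
Let $\Gamma$ be a group which satisfies \eqref{eq:T} and is not virtually cyclic. Suppose that $\Gamma$ acts geometrically on a $C'(\kappa)$ complex with $\kappa\le 1/10$, and that
\begin{equation}\label{eq:squares}
\sum_{F'\ne F}|F\cap F'|^2\le(1-9\kappa)^2|F|^2\qquad\text{for every face }F.
\end{equation}
Then $\Gamma$ is PPermF.
\end{thm}

\begin{cor}\label{cor:examples}
The following groups are PPermF.
\begin{enumerate}[(1)]
\item With probability tending to $1$ as $\ell\to\infty$, the quotient of $\bF_k$ by $m$ independent, uniformly random, cyclically reduced words of length $\ell$, where $k$ and $m\le k-2$ are fixed.
\item The quotient of $\bF_k$, $k\geq2$, by $w_1^n,\dots,w_m^n$, for any nontrivial words $w_i$ and all sufficiently large $n$.
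\item Every torsion-free uniform lattice of Bourdon's building $I_{p,q}$ with $p\ge q+17$.
\end{enumerate}
\end{cor}

To our knowledge, (1) is new for every $m\geq1$, and the property was not known for any lattice in a thick hyperbolic building. We prove existence only, and make no claim about uniformly random permutation representations. Generic presentations with $m\ge k-1$ violate \eqref{eq:squares}, and we leave that range open.

The permutations come from the following theorem, which does not involve small cancellation. We write $|a|=\sum_g|a(g)|\,g$.

\begin{thm}\label{thm:cube}
Let $\Gamma$ be an infinite hyperbolic group satisfying \eqref{eq:T}, acting geometrically on a $\mathrm{CAT}(0)$ cube complex with set of hyperplanes $\cH$. Let $A\subset\bC[\Gamma]$ be a finite set of self-adjoint elements and let $\varepsilon>0$. Then there are arbitrarily large finite $\Gamma$-sets $X$ with
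\[
\norm{\pi_X^0(a)}\le\norm{\pi_\cH(|a|)}+\varepsilon\qquad\text{for all }a\in A.
\]
\end{thm}

Each hyperplane will act on a product set by reading one coordinate and adding a random function of it to other coordinates, as in a round of a Feistel cipher. Crossing hyperplanes leave each other's coordinates alone, so they commute. Obtaining commutation relations by assigning coordinates to colors is a technique from the tensor models of Charlesworth and Collins \cite{CC} and their permutation version in \cite{CdSHJKN}. We compare our representation with a randomly signed one. The signed representation is estimated by the trace method on a graph with few short cycles, as in the work of Bilu and Linial \cite{BL} and of Mohanty, O'Donnell and Paredes \cite{MOP}. The comparison resembles the analysis of the zig-zag product in \cite{BT}. Passing to high powers and using rapid decay is a device taken from \cite{LM}.

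To deduce Theorem \ref{thm:main}, we choose the cubulation after $A$ has been given. Wise \cite{Wi} cubulated small cancellation groups with walls that cross each face antipodally, and non-antipodal walls appear in \cite{MP}. Our walls leave each face at a random point. Condition \eqref{eq:squares} then shows that they can be chosen to have little overlap with prescribed subsets of the group. A similar comparison of perimeter and thickness occurs in the bounds of Bourdon and Kleiner on conformal dimension \cite{BK}.

\section{Preliminaries}

\subsection{Hyperbolic groups}
If there is an equivariant map of $\Gamma$-sets $\cW'\to\cW$, then
\begin{equation}\label{eq:herz}
\norm{\pi_{\cW'}(a)}\le\norm{\pi_\cW(|a|)},
\end{equation}
by the Cauchy--Schwarz inequality on each fiber. In particular, $\norm a_2\le\norm{\lambda(a)}\le\norm{\pi_\cW(|a|)}$ for nonempty $\cW$.

Let a hyperbolic group $\Gamma$ act geometrically on a connected graph with base vertex $o$, and put $|g|=d(o,go)$. We use the following standard facts. The letter $C$ denotes a constant that may change from line to line.
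\begin{enumerate}[(H1)]
\item If $a$ is supported on $\{|g|\le R\}$, then $\norm{\lambda(a)}\le C(R+1)^C\norm a_2$ \cite{dlH}.
\item If $\Gamma$ is not virtually cyclic and has no nontrivial finite normal subgroup, then $C_r^*(\Gamma)$ is simple \cite{AM}.
\item A path of length $n$ passes within $C\log(n+2)$ of every point of a geodesic with the same endpoints \cite[III.H.1.6]{BH}.
\item Let $u',v'$ be closest points to $u,v$ in a convex set of vertices. Then either $d(u',v')\le C$, or $d(u,u')+d(u',v')+d(v',v)\le d(u,v)+C$.
\end{enumerate}

\subsection{Cube complexes}
Let $\Gamma$ and the cube complex $Z$ be as in Theorem \ref{thm:cube}, and let $D=\dim Z$. Unless we say otherwise, distances and geodesics refer to the $1$-skeleton.

For vertices $u,v$, let $\cH(u,v)$ be the set of hyperplanes separating them, ordered by $h\prec h'$ if $h$ separates $u$ from $h'$. Two elements are incomparable exactly when they cross. Geodesics from $u$ to $v$ correspond to linear extensions of this order, and vertices of the interval $[u,v]$ correspond to down-sets. A down-set is determined by its at most $D$ maximal elements, so $[u,v]$ has at most $(d(u,v)+1)^D$ vertices. If $h\prec h'$ with nothing in between, then $h,h'$ are dual to consecutive edges of some geodesic.

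Since $Z$ is hyperbolic and uniformly locally finite, there is a constant $C_1$ with the following property \cite[\S7]{Hag}: if every member of one set of hyperplanes crosses every member of another, then one of the two sets has at most $C_1$ elements.

\begin{lem}\label{lem:symmetry}
There is a constant $C_2$ such that no $\gamma\in\Gamma\setminus\{1\}$ preserves each of more than $C_2$ disjoint nonempty sets of pairwise crossing hyperplanes.
\end{lem}

\begin{proof}
We use the $\mathrm{CAT}(0)$ metric. The hyperplanes of one such set intersect in a nonempty closed convex $\gamma$-invariant set $K$. Projection to $K$ commutes with $\gamma$ and does not increase distances, so $K$ meets the set $\operatorname{Min}(\gamma)$ of points of minimal displacement.

Suppose $\gamma$ has finite order. Its centralizer is finite and acts cocompactly on $\operatorname{Min}(\gamma)$, and there are finitely many conjugacy classes of such elements. Hence $\operatorname{Min}(\gamma)$ has uniformly bounded diameter. If $\gamma$ has infinite order, then $K$ contains an axis of $\gamma$, and all axes are uniformly close by hyperbolicity. In either case, all the hyperplanes in question meet one ball of uniformly bounded radius.
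\end{proof}

\subsection{Colors}
Let $\Gamma_0$ be a normal subgroup of finite index and put $G=\Gamma/\Gamma_0$. We write $\bar g$ for the image of $g\in\Gamma$ in $G$. The \emph{color} $[h]$ of a hyperplane is its $\Gamma_0$-orbit, and $\cC$ is the finite $G$-set of colors. The \emph{star} $\st(c)$ consists of $c$ and the colors of all hyperplanes that cross a hyperplane of color $c$. Two hyperplanes \emph{meet} if they are equal or cross, and they are \emph{linked} if some hyperplane meets both.

\begin{lem}\label{lem:colors}
Given $r_0$, one can choose $\Gamma_0$ so that the following hold whenever $\Omega$ is a set of hyperplanes dual to edges of a ball of radius $r_0$.
\begin{enumerate}[(a)]
\item Distinct $h,h'\in\Omega$ have distinct colors, and $[h']\in\st[h]$ only if they cross.
\item If $h,h'\in\Omega$ and $\st[h]\cap\st[h']\ne\emptyset$, then $h,h'$ are linked.
\item If $\sigma$ is a permutation of $\Omega$ and some $g\in G$ satisfies $g[h]=[\sigma h]$ for all $h\in\Omega$, then $\sigma$ is induced by an element of $\Gamma$.
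\end{enumerate}
\end{lem}

\begin{proof}
There are finitely many $\Omega$ up to translation, and each property passes to smaller normal subgroups. So we may treat one instance at a time.

Hyperplane stabilizers $\Gamma_h$ are quasiconvex, and quasiconvex subgroups of $\Gamma$ are separable \cite{Ag,HaW}. Two results of Minasyan therefore apply. Products of finitely many quasiconvex subgroups are closed in the profinite topology \cite{Min1}. Also, $\overline H\cap\overline{H'}=\overline{H\cap H'}$ in the profinite completion whenever $H,H'$ are quasiconvex \cite[Theorem 1.1]{Min2}.

Consider the sets of $\gamma\in\Gamma$ for which $\gamma h'$ equals $h$, crosses $h$, or is linked to $h$. They are finite unions of sets of the form $\Gamma_hu$, $\Gamma_hu\Gamma_{h'}$ and $\Gamma_h\Gamma_lu\Gamma_{h'}$ respectively, so they are closed. If one of them omits $1$, it is disjoint from a suitable $\Gamma_0$. This gives (a) and (b).

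For (c), each set $E_h=\{\gamma:\gamma h=\sigma h\}$ is empty or a left coset of a quasiconvex subgroup. Two such cosets satisfy $\overline E\cap\overline{E'}=\overline{E\cap E'}$, by the first result if they are disjoint and by the second if they are not. Intersections of quasiconvex subgroups are quasiconvex, so this extends to finitely many cosets. Thus if $\bigcap_hE_h=\emptyset$, then $\bigcap_h\overline{E_h}=\emptyset$. By compactness, the images of the $E_h$ in some finite quotient have empty intersection.
\end{proof}

\section{Permutation models for cubulated groups}

This section proves Theorem \ref{thm:cube}. The main notation is collected in Appendix \ref{app}.

By \eqref{eq:herz} we may subdivide $Z$, and hence give the hyperplanes $\Gamma$-invariant co-orientations. Fix $r_0\ge(2C_1+C_2+1)D+2$, to be specified in \S\ref{sec:signs}, and take $\Gamma_0$ from Lemma \ref{lem:colors}. Put $\nu=\#\cC$. The model depends on an integer $r\to\infty$. Until \S\ref{sec:signs}, constants may depend on $\Gamma_0$ but not on $r$.

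\subsection{The model}
Set
\[
J_0=\nu\lceil\log_2r\rceil,\qquad J=J_0+3\nu,\qquad N=\lceil e^{r^2}\rceil,\qquad\eta=e^{-r^2/4}.
\]
The set of \emph{labels} is $\Theta=G\times\{1,\dots,N\}$, with the free left action of $G$.

Let $V_0$ and $U_0$ be the sets of functions $G\to\bZ/(\#G)\bZ$ with sum $1$ and sum $0$, respectively. The translation action of $G$ on $V_0$ is free, because the sum of a function invariant under a subgroup is a multiple of the order of that subgroup. Fix a prime $p\in(4r,8r)$. For $1\le j\le J$, let $V_j=U_j$ be the group of functions $G\to(\bZ/p\bZ)^{n_j}$, where $n_j\geq1$ is chosen below. The group $U=\prod_{j=0}^JU_j$ acts simply transitively on $V=\prod_{j=0}^JV_j$ by addition. Define
\[
X=V^\cC,\qquad(gx)_{gc}=g\,x_c\quad(g\in G).
\]
We write $x_c^j\in V_j$ for the components of a \emph{state} $x\in X$.

\begin{notation}
A \emph{$j$-read} is a pair $(c,y)$ with $c\in\cC$ and $y\in V_0\times\dots\times V_j$. A $(-1)$-read is just a color. A \emph{$j$-symbol} is a $j$-read together with a label. We call $j$ the \emph{level}. Reads and symbols can be truncated to lower levels. The group $G$ acts freely on symbols, and on reads of level at least $0$.
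\end{notation}

For $0\le j\le J$, each $(j-1)$-symbol $s$ of color $c$, and each color $e\notin\st(c)$, we shall choose $b_e(s)\in U_j$ with $b_{ge}(gs)=g\,b_e(s)$. Given these, define a permutation $t_{c,\theta}$ of $X$. It fixes the coordinates in $\st(c)$, and it acts on the others by
\[
x_e^j\longmapsto x_e^j+b_e(c,x_c^0,\dots,x_c^{j-1},\theta).
\]
Then $gt_{c,\theta}g^{-1}=t_{gc,g\theta}$. If $c'\in\st(c)$, then $t_{c,\theta}$ and $t_{c',\theta'}$ commute, since neither changes the coordinate read by the other.

On $\ell^2(X)$, let $P_c$ be the orthogonal projection onto the functions of the coordinates in $\st(c)$. Let $M_cf(x)$ be the average of $f(t_{c,\theta}x)$ over $\theta\in\Theta$.

\begin{lem}\label{lem:code}
For large $r$, the numbers $n_j$ and the elements $b_e(s)$ can be chosen so that:
\begin{enumerate}[(i)]
\item for each $e$ and each $j\ge1$, no nontrivial integer combination of the $b_e(s)\in U_j$ with coefficients of $\ell^1$-norm at most $4r$ vanishes;
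\item $\norm{M_c-P_c}\le\eta$ for all $c$;
\item $\log\log\#X=O(\log^2r)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $b_e(s)$ independently and uniformly on representatives of the $G$-orbits of pairs $(s,e)$, and extend equivariantly. Let $L_j$ be the number of $(j-1)$-symbols. At level $j$ there are at most $\nu(2L_j+1)^{4r}$ combinations in (i). Each involves some independent variable multiplied by a nonzero element of $(\bZ/p\bZ)[G]$, so it vanishes with probability at most $p^{-n_j}$. Take $n_j$ minimal with $p^{n_j}\ge4J\nu(2L_j+1)^{4r}$. Then (i) fails with probability at most $1/4$. Moreover $\log L_{j+1}\le Cr\log L_j$, which gives (iii).

When the coordinates in $\st(c)$ are fixed, $M_c$ is an average of translations in $U^{\cC\setminus\st(c)}$. For fixed $g\in G$, the $N$ translations with labels $(g,i)$ are independent and uniform. By Hoeffding's inequality, the average over them of a nontrivial character has modulus greater than $\eta$ with probability at most $4e^{-N\eta^2/4}$. There are at most $\nu(\#G)(\#X)^2$ such events. By (iii), their total probability tends to $0$, which gives (ii).
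\end{proof}

Fix such a choice. For a representative $y$ of each $G$-orbit of $J$-reads, choose a uniform label $\vartheta(y)$ and a uniform sign $\epsilon(y)$, all independent. Extend them by $\vartheta(gy)=g\vartheta(y)$ and $\epsilon(gy)=\epsilon(y)$. Let $\epsilon_c$ be multiplication by $\epsilon(c,x_c)$, and define
\[
T_cf(x)=f(t_{c,\vartheta(c,x_c)}x),\qquad T_c'=T_c+(\epsilon_c-1)P_c,\qquad S_c=T_c+(\epsilon_c-1)M_c.
\]
The operator $T_c$ is a permutation matrix, since $x_c$ is not changed. It commutes with $P_c$ and is the identity on its range, so $T_c'$ is unitary. If $c'\in\st(c)$, then each of $T_c,P_c,M_c,\epsilon_c$ commutes with each of $T_{c'},P_{c'},M_{c'},\epsilon_{c'}$ and with their adjoints.

For an edge path from $u$ to $v$ crossing $h_1,\dots,h_n$, put $T(u,v)=T_{[h_1]}^{\pm1}\cdots T_{[h_n]}^{\pm1}$, with signs given by the co-orientations. This is unchanged by backtracking and by moving across a square, so it depends only on $u$ and $v$. Let $G$ act on $\ell^2(X)$ by $gf(x)=f(g^{-1}x)$. Since $\bar g\,T(u,v)\,\bar g^{-1}=T(gu,gv)$, the formula
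\[
\pi(g)=T(o,go)\,\bar g
\]
defines a permutation representation of $\Gamma$. This is the action on $X$ that we use.

The same construction with $T'_c$ gives a unitary representation $\pi'$. With $S_c$, using only geodesics and adjoints in place of inverses, it gives operators $S(g)$ with $S(g)^*=S(g^{-1})$. We extend $S$ linearly. By Lemma \ref{lem:code}(ii),
\begin{equation}\label{eq:sparse}
\norm{S(g)-\pi'(g)}\le(1+2\eta)^{|g|}-1.
\end{equation}

\subsection{Combinatorics of labelled segments}
Nothing in this subsection is random.

\begin{defn}
A \emph{segment} $I$ consists of vertices $u,v$ with $d(u,v)\le r$, a starting state $x\in X$, and a label $\theta(h)$ for each $h\in\cH(u,v)$. We identify $I$ with this labelled poset. Follow a geodesic from $u$ to $v$, and apply $t_{[h],\theta(h)}^{\pm1}$ to the state on crossing $h$. The \emph{read} of $h$ is its color together with the $[h]$-coordinate of the state at that moment. Adding the label gives its \emph{symbol}. Their truncations to level $j$ are denoted by $y_j(h)$ and $s_j(h)$. A \emph{prefix} of $I$ is a down-set with its labels, viewed as a segment starting from $(u,x)$.
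\end{defn}

The reads and the final state do not depend on the geodesic. If $[h]=e$, the $V_j$-component of the read of $h$ is
\begin{equation}\label{eq:read}
x_e^j+\sum_{w\prec h,\ [w]\notin\st(e)}\pm\,b_e(s_{j-1}(w)).
\end{equation}
By Lemma \ref{lem:colors}(a), consecutive members $w,w'$ of a saturated chain in $I$ satisfy $[w']\notin\st[w]$. We shall pass information along such chains, losing one level each time a new color appears.

\begin{lem}\label{lem:girth}
Distinct hyperplanes of a segment have distinct $J_0$-reads.
\end{lem}

\begin{proof}
Call two distinct hyperplanes of a segment a \emph{$j$-pair} if they have the same $j$-read. They have the same color, so they do not cross. Let $\ell_j$ be the least difference between the positions of a $j$-pair, over all segments and geodesics, with $\ell_j=\infty$ if there is none. Then $\ell_j$ is nondecreasing and $\ell_0\ge2$. It suffices to prove $\ell_j\ge2\ell_{j-\nu}-1$ for $j\geq\nu$, since this gives $\ell_{J_0}>r$.

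Put $\ell=\ell_{j-\nu}$, and suppose a $j$-pair $h\prec h'$ occupies positions $0$ and $n=\ell_j\le2\ell-2$. By minimality, every hyperplane positioned between them lies between them in the order $\prec$. Let $w$ be the one at position $\lfloor n/2\rfloor$. It is less than $\ell$ steps from both ends. Take a saturated chain $h=w_0\prec\dots\prec w_t=w$, and let $m_i$ be the number of colors among $w_0,\dots,w_{i-1}$.

We claim that each $w_i$ forms a $(j-m_i)$-pair with some $w_i'$ positioned in $[0,n]$. Such a $w_i'$ is at least $\ell$ steps from $w_i$, so it comes after $w$. The claim holds for $i=0$. For $i\ge1$, let $w_a$ be the first member of the chain with color $e=[w_{i-1}]$, so that $m_a<m_i$. Put $j'=j-m_a\geq1$. Since $w_a$ and $w_a'$ have the same $j'$-read, the terms $\pm b_e(s_{j'-1}(\cdot))$ contributed between them sum to zero. One of these terms comes from $w_i$. By Lemma \ref{lem:code}(i), another has the same symbol, which proves the claim.

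For $i=t$ the claim is impossible, since no position in $[0,n]$ is $\ell$ or more steps from $w$.
\end{proof}

For states $x,x'$, a color $e$ and $j\ge1$, Lemma \ref{lem:code}(i) shows that $x_e^j-(x')_e^j$ has at most one expression as an integer combination of the $b_e(s)$ with coefficients of $\ell^1$-norm at most $2r$. Let $K(x,x')$ be the set of symbols with nonzero coefficient in one of these expressions. Then $\#K(x,x')\le2r\nu J$ and $K(x,x)=\emptyset$.

\begin{lem}\label{lem:transfer}
Let $I,I'$ be segments with starting states $x,x'$. Suppose $h\in I$ and $h'\in I'$ have the same $j$-read, where $j\ge J_0+\nu$. Let $w\prec h$, and suppose that no $z$ with $w\preceq z\prec h$ has a symbol of level at least $j-\nu$ in $K(x,x')$. Then some $w'\prec h'$ has the same $(j-\nu)$-symbol as $w$.
\end{lem}

\begin{proof}
Take a saturated chain $h=w_0\succ\dots\succ w_t=w$, define $m_i$ as before, and put $w_0'=h'$. We show by induction that for $i\ge1$, some $w_i'\prec h'$ has the same $(j-m_i)$-symbol as $w_i$.

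Choose $w_a$, $e$ and $j'$ as in the previous proof. Equating the expressions \eqref{eq:read} for $w_a$ and $w_a'$ at level $j'$ writes $x_e^{j'}-(x')_e^{j'}$ as a sum over predecessors of $w_a'$ minus a sum over predecessors of $w_a$. The symbol $s_{j'-1}(w_i)$ occurs in the latter sum, and only once by Lemma \ref{lem:girth}. It is not in $K(x,x')$, so it also occurs in the former sum.
\end{proof}

\begin{lem}\label{lem:determine}
Among segments of length less than $r$ starting from a given $(o,x)$, the $(J_0+\nu)$-read of a hyperplane $h$ determines the prefix $\{w\prec h\}$, and its $(J_0+\nu)$-symbol determines the prefix $\{w\preceq h\}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:transfer} with $x=x'$, the data determine the set of $J_0$-symbols of the prefix. So it suffices to show that two such segments $I,I'$ with the same set of $J_0$-symbols are equal.

Let $w$ be minimal in $I$, and let $w'\in I'$ have the same $J_0$-symbol. If $w\notin I'$, prepend to $I'$ the reverse of the labelled edge at $o$ dual to $w$. This gives a segment in which $w$ and $w'$ contradict Lemma \ref{lem:girth}. Hence $w\in I'$. It is minimal there, so it has the same read as in $I$. Lemma \ref{lem:girth} gives $w'=w$, so the labels agree. Now cross $w$ and continue by induction.
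\end{proof}

Two hyperplanes of one segment may still use the same random variables, because these are indexed by $G$-orbits. This coincidence is enough to determine most of what precedes them.

\begin{lem}\label{lem:self}
For each $x\in X$ there is a list of at most $r^C$ segments with the following property. Let $I$ have length less than $r$ and start from $(o,x)$, and suppose distinct $h,h'\in I$ have $J$-reads in the same $G$-orbit. Then some prefix of $I$ on the list contains all but $C$ elements of $\{w\preceq h\}$.
\end{lem}

\begin{proof}
Put $j_1=J_0+\nu=J-2\nu$. Let $K$ be the union of the $G$-translates of the sets $K(gx,x)$, $g\in G$. Let $B_0$ be the down-set of $I$ generated by the hyperplanes that have a symbol of level at least $j_1$ in $K$. Let $B_1\supseteq B_0$ be the largest down-set all of whose $j_1$-symbols are $G$-translates of those of $B_0$. By Lemma \ref{lem:determine}, applied to maximal elements, there are at most $(\#K+1)^D(r\#G+1)^D$ possibilities for $B_1$. These form the list.

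Write $y_J(h')=g\,y_J(h)$. By Lemma \ref{lem:girth}, $g\ne1$. Translating $I$ by a lift of $g$ gives a segment with starting state $gx$, which we compare with $I$ using Lemma \ref{lem:transfer}. For each $w\prec h$ outside $B_0$, we obtain $\varphi(w)\prec h'$ with
\[
s_{J-\nu}(\varphi(w))=g\,s_{J-\nu}(w).
\]
It is unique by Lemma \ref{lem:girth}. If $z\prec w$ is also outside $B_0$, then Lemma \ref{lem:transfer} for the pair $w,\varphi(w)$, together with Lemma \ref{lem:girth}, gives $\varphi(z)\prec\varphi(w)$. In particular, if $\varphi(w)\in B_1$, then every $z\preceq w$ lies in $B_0$ or has $\varphi(z)\in B_1$, and so $w\in B_1$.

The same argument applies with $h$ and $h'$ exchanged. Therefore $\varphi$ is an order isomorphism
\[
E=\{w\prec h\}\setminus B_1\ \longrightarrow\ E'=\{w\prec h'\}\setminus B_1.
\]
It satisfies $[\varphi(w)]=g[w]$, and it has no fixed point because $G$ acts freely on symbols.

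It remains to bound $\#E$. Define the \emph{height} of $w\in I\setminus B_1$ as the size of a longest chain in $I\setminus B_1$ ending at $w$. Both $E$ and $E'$ are down-sets of $I\setminus B_1$, so $\varphi$ preserves height. Put $t=2C_1+C_2+1$ and let $\Omega$ be the set of elements of height at most $t$. Elements of equal height cross, so $\#\Omega\le tD$. Since $\Omega$ is a down-set, its members are dual to edges within $tD\le r_0$ of the endpoint of $B_1$.

Suppose $\#E>tD+C_1$. Then more than $C_1$ elements of $E$ have height greater than $t$, and each of them crosses every member of $\Omega\setminus E$. Hence $\#(\Omega\setminus E)\le C_1$, and likewise $\#(\Omega\setminus E')\le C_1$. So for more than $C_2$ heights, the whole set of elements of that height lies in $\Omega\cap E\cap E'$ and is permuted by $\varphi$. By Lemma \ref{lem:colors}(c), one nontrivial element of $\Gamma$ induces all these permutations. This contradicts Lemma \ref{lem:symmetry}.
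\end{proof}

\subsection{The moment estimate}

\begin{prop}\label{prop:moment}
If $a$ is supported on $\{|g|<r\}$, then
\[
\bE\norm{S(a)}\le e^{C\log^2r}\norm a_2.
\]
\end{prop}

\begin{proof}
We have $S_cf(x)=\sum_\theta\omega(c,x_c,\theta)f(t_{c,\theta}x)$, and $S_c^*$ is given by the same formula with $t_{c,\theta}^{-1}$, where
\[
\omega(y,\theta)=\mathbf 1_{\vartheta(y)=\theta}+\frac{\epsilon(y)-1}{\#\Theta}.
\]
This function is $G$-invariant, and direct computation gives
\begin{equation}\label{eq:omega}
\bE\,\omega(y,\theta)=0,\qquad\sum_\theta|\omega(y,\theta)|\le3,\qquad\sum_\theta\omega(y,\theta)^2=1.
\end{equation}
For a subset $B$ of a segment, put $\omega(B)=\prod_{h\in B}|\omega(s_J(h))|$.

Expand $\Tr\,(S(a)S(a)^*)^q$. A term consists of a state $x_0$, elements $g_1,\dots,g_{2q}\in\Gamma$, and segments $I_1,\dots,I_{2q}$. Here $I_i$ runs from $o$ to $g_io$, starts in state $x_{i-1}$ and ends in state $\bar g_ix_i$, and $x_{2q}=x_0$. The modulus of the term is $\prod_ia_i(g_i)\omega(I_i)$, where $a_i=|a|$ for odd $i$ and $a_i=|a^*|$ for even $i$.

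Call two distinct crossings \emph{partners} if their $J$-reads lie in the same $G$-orbit. By \eqref{eq:omega}, a term has expectation zero unless every crossing has a partner. We bound the sum of the moduli of the remaining terms, for every value of the random variables.

We first split each $I_i$ into three parts. Let $B$ be the down-set generated by the crossings with a partner in $I_1,\dots,I_i$. For each maximal element $h$ of $B$, take the prefix $\{w\prec h\}$ if $h$ has a partner in an earlier segment, and otherwise take the prefix from Lemma \ref{lem:self}. Let $I_i^-$ be the union of these at most $D$ prefixes. Every element of the up-set $I_i\setminus(B\cup I_i^-)$ has a partner in a later segment. Let $I_i^+$ be this up-set with its minimal elements removed, and put $I_i^0=I_i\setminus(I_i^-\cup I_i^+)$. Then $\#I_i^0\le C$.

By Lemmas \ref{lem:determine} and \ref{lem:self}, once $x_0$ and the data with index less than $i$ are given, there are at most $(qr)^C$ possibilities for $I_i^-$. Reversing $I_i$ and translating by $g_i^{-1}$ gives a segment starting from $(o,x_i)$, in which $I_i^+$ becomes a prefix. By Lemma \ref{lem:determine}, once $x_{2q}$ and the data with index greater than $i$ are given, there are at most $(qr)^C$ possibilities for this prefix.

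Let $u_i$ be the endpoint of $I_i^-$ and put $u_i'=g_i^{-1}u_i$. Define
\[
\psi_i(u)^2=\sum_{g:\,u\in[o,go]}a_i(g)^2,\qquad\psi_i'(u)^2=\sum_{g:\,u\in[o,g^{-1}o]}a_i(g)^2.
\]
Both functions have squared $\ell^2$-norm at most $r^D\norm a_2^2$. Since vertex stabilizers have bounded order, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:schur}
\sum_{g:\,u\in[o,go]}a_i(g)\,\psi_i'(g^{-1}u)\le Cr^{D/2}\norm a_2\,\psi_i(u),
\end{equation}
and symmetrically with $\psi_i$ and $\psi_i'$ exchanged. For a nonzero term, write $a_i(g_i)\omega(I_i)=\sqrt{\alpha_i\beta_i}$, where
\[
\alpha_i=a_i(g_i)\frac{\psi_i'(u_i')}{\psi_i(u_i)}\,\omega(I_i^0)\,\omega(I_i^+)^2,\qquad
\beta_i=a_i(g_i)\frac{\psi_i(u_i)}{\psi_i'(u_i')}\,\omega(I_i^0)\,\omega(I_i^-)^2.
\]

Fix $x_0$ and the data with index less than $i$, and sum $\alpha_i$. There are $(qr)^C$ choices of $I_i^-$, and each fixes $u_i$. Given $g_i$, there are at most $r^D$ choices of the set $I_i^0$. By \eqref{eq:omega}, the sum over the labels of $I_i^0\cup I_i^+$ contributes at most $3^C$. The sum over $g_i$ is bounded by \eqref{eq:schur}. The total is at most $(qr)^C\norm a_2$.

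The same bound holds for the sum of $\beta_i$ when the later data are fixed. For this we use the reversed segment, noting that its prefix $I_i^+$ determines $u_i'$ up to boundedly many choices. We sum $\prod_i\alpha_i$ starting from the last index and $\prod_i\beta_i$ starting from the first. The Cauchy--Schwarz inequality then gives
\[
\bE\Tr\,(S(a)S(a)^*)^q\le\#X\cdot\big((qr)^C\norm a_2\big)^{2q}.
\]
Take $q=\lceil\log\#X\rceil$ and use Lemma \ref{lem:code}(iii).
\end{proof}

\begin{cor}\label{cor:signed}
For self-adjoint $a\in\bC[\Gamma]$ and $\varepsilon>0$, we have $\norm{\pi'(a)}<\norm{\lambda(a)}+\varepsilon$ with probability tending to $1$ as $r\to\infty$.
\end{cor}

\begin{proof}
Let $a$ be supported on $\{|g|\le R_0\}$, with $R_0\geq1$, and put $n=\lfloor(r-1)/R_0\rfloor$. Apply \eqref{eq:sparse} and Proposition \ref{prop:moment} to $a^n$. Since $\norm{a^n}_2\le\norm{\lambda(a)}^n$,
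\[
\bE\norm{\pi'(a)}^n\le e^{C\log^2r}\norm{\lambda(a)}^n+\big((1+2\eta)^r-1\big)\norm a_1^n.
\]
The last term is at most $e^{-r^2/5}$ for large $r$. The claim follows from Markov's inequality.
\end{proof}

\subsection{Removing the signs}\label{sec:signs}
The operators $T_c$ and $T_c'$ differ only on the range of $P_c$. We show that an eigenvector of $\pi(a)$ with a large eigenvalue has almost no component there.

Let $P_0$ be the projection onto the constants. For a hyperplane $h$ and an endpoint $v$ of an edge dual to $h$, put
\[
Q_h=T(o,v)\,(P_{[h]}-P_0)\,T(v,o).
\]
This projection does not depend on $v$, because $P_{[h]}$ commutes with $T_c$ for $c\in\st[h]$. Moreover $\pi(g)Q_h\pi(g)^{-1}=Q_{gh}$.

\begin{lem}\label{lem:orthogonal}
If $h,h'$ are dual to edges of a ball of radius $r_0$ and are not linked, then $Q_hQ_{h'}=0$.
\end{lem}

\begin{proof}
Choose closest vertices $v,v'$ in the carriers of $h,h'$. A geodesic between them crosses only hyperplanes separating $h$ from $h'$. These are dual to edges of the same ball, so by Lemma \ref{lem:colors}(a) their colors lie outside $\st[h']$. Consequently, the permutation underlying $T(v,v')$ translates the coordinates in $\st[h']$ by a function of the other coordinates. By Lemma \ref{lem:colors}(b), $P_{[h]}$ averages over all the coordinates in $\st[h']$. Hence $P_{[h]}T(v,v')P_{[h']}=P_0$.
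\end{proof}

\begin{lem}\label{lem:linked}
Let $f\in\bC[\Gamma]$ have nonnegative coefficients, let $h\in\cH$, and put $\rho=\norm{\pi_\cH(f)}$. There is a constant $C$, independent of $\Gamma_0$, such that
\[
\sum_{g:\ h,\,gh\text{ linked}}f^n(g)\le Cn^C\rho^n\qquad(n\ge2).
\]
\end{lem}

\begin{proof}
Suppose $l$ meets both $h$ and $gh$. By hyperbolicity, a geodesic from $o$ to $go$ stays within $C$ of $h\cup l\cup gh$. It therefore contains vertices $z_1,z_2$, in this order, such that each of the pairs $(o,z_1)$, $(z_1,z_2)$, $(z_2,go)$ lies within $C$ of a single hyperplane.

Let $g=g_1\cdots g_n$ with all $g_i$ in the support of $f$. By (H3), applied twice, there are $t_1\le t_2$ such that $g_1\cdots g_{t_i}o$ is within $C\log n$ of $z_i$. Cut the product at $t_1$ and $t_2$. Each of the three factors maps some hyperplane within $C\log n$ of $o$ to another such hyperplane. There are at most $Cn^C$ choices for the cuts and the hyperplanes. A factor of length $t$ that maps $h_1$ to $h_2$ has total weight $\langle\pi_\cH(f)^t\delta_{h_1},\delta_{h_2}\rangle\le\rho^t$.
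\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cube}]
Let the elements of $A$ be supported on $\{|g|\le R_0\}$. Choose $\delta>0$ with $2R_0\norm a_1\delta\le\varepsilon/2$ for all $a\in A$. Let $n$ be a large integer, to be fixed independently of $\Gamma_0$, and take $r_0\ge(2n+1)R_0$.

Let $a\in A$ and $\rho=\norm{\pi_\cH(|a|)}$. Suppose $\xi$ is a unit eigenvector of $\pi(a)$ with mean zero and eigenvalue $\mu$, where $|\mu|\ge\rho+\varepsilon$. Let $h$ be dual to an edge of the ball of radius $R_0$ about $o$. Since $Q_h\pi(g)Q_h=Q_hQ_{gh}\pi(g)$, Lemmas \ref{lem:orthogonal} and \ref{lem:linked} give
\[
\mu^{2n}\norm{Q_h\xi}^2\le\norm{Q_h\pi(a^{2n})Q_h}\le Cn^C\rho^{2n}.
\]
Fix $n$ so large that this forces $\norm{Q_h\xi}\le\delta$ for all such $a$ and $h$.

Expand $\pi(g)-\pi'(g)$ as a telescoping sum along a geodesic, keeping the primed factors on the left. Since $T_c^{\pm1}-(T_c')^{\pm1}=(1-\epsilon_c)P_c$, we obtain for $|g|\le R_0$
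\[
\norm{\pi(g)\xi-\pi'(g)\xi}\le2\sum_{h\in\cH(o,go)}\norm{Q_h\pi(g)\xi}=2\sum_{h\in\cH(g^{-1}o,o)}\norm{Q_h\xi}\le2R_0\delta.
\]
Therefore $\norm{\pi'(a)}\ge\rho+\varepsilon/2\ge\norm{\lambda(a)}+\varepsilon/2$. By Corollary \ref{cor:signed}, the probability that this happens for some $a\in A$ tends to $0$ as $r\to\infty$. Finally, $\#X\to\infty$ with $r$.
\end{proof}

\section{Proof of the main result}

Let $\Gamma$ act on a $C'(\kappa)$ complex $Y$ as in Theorem \ref{thm:main}. Small cancellation gives a linear isoperimetric inequality, so $\Gamma$ is hyperbolic. Subdividing all edges equally preserves the hypotheses, so we assume that $\kappa|F|\ge10$ for every face $F$. From now on, $o$ is a vertex of $Y$, distances refer to the $1$-skeleton of $Y$, and constants depend only on the action on $Y$.

\subsection{Galleries and walls}

\begin{defn}
A \emph{gallery} is a sequence of faces $F_1,\dots,F_n$ such that consecutive faces are distinct and share an edge, and for $1<i<n$ the arcs $F_{i-1}\cap F_i$ and $F_i\cap F_{i+1}$ are at least $2\kappa|F_i|$ apart along $\partial F_i$.
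\end{defn}

\begin{lem}\label{lem:gallery}
Let $F_1,\dots,F_n$ be a gallery. Every geodesic $\gamma$ from a vertex of $F_1$ to a vertex of $F_n$ is a concatenation $\gamma_1\cdots\gamma_n$ with $\gamma_i\subseteq\partial F_i$. In particular, nonconsecutive faces are disjoint and $d(F_1,F_n)\ge n-2$. Moreover, a gallery is determined by its first and last faces.
\end{lem}

\begin{proof}
Consider paths $\sigma=\sigma_1\cdots\sigma_n$ with $\sigma_i\subseteq\partial F_i$ and the same endpoints as $\gamma$, together with disc diagrams $\Delta$ between $\sigma$ and $\gamma$. Minimize first the area of $\Delta$ and then the length of $\sigma$. Then $\Delta$ is reduced and $\sigma$ does not backtrack. If $\Delta$ has no $2$-cells, then $\sigma=\gamma$, as required.

Suppose a cell of $\Delta$ maps to the face $F$ and shares an edge with $\sigma_i$. Then $F\ne F_i$, since otherwise we could push $\sigma_i$ across the cell. So a subpath of $\sigma_i$ on the boundary of this cell has length less than $\kappa\min(|F|,|F_i|)$. For $1<i<n$ it cannot be all of $\sigma_i$. Hence a subpath of $\sigma$ on the boundary of the cell has length less than $2\kappa|F|$. A subpath of $\gamma$ there has length at most $|F|/2$.

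Spurs of $\Delta$ occur only where $\sigma$ and $\gamma$ join. Remove them repeatedly. The remaining diagram is bounded by a subpath of $\sigma$ and a subpath of $\gamma$, so by the bounds above it is not a single cell. If it has a $2$-cell, then by Greendlinger's lemma \cite[Theorem 9.4]{MW} it has two cells whose boundaries each consist of at most three pieces and a subpath of the boundary of the diagram. These two outer subpaths have disjoint interiors, so one of them contains at most one of the two junctions in its interior. Its length is then less than $(1/2+2\kappa)|F|$. But its length also exceeds $(1-3\kappa)|F|$, which contradicts $\kappa\le1/10$. This proves the first assertion. The second follows because $|\gamma_i|\ge2\kappa|F_i|$ for $1<i<n$.

Let $(F_j')$ be another gallery with the same ends, giving a decomposition $(\gamma_j')$ of the same geodesic. Suppose an inner face $F_i$ is not among the $F_j'$. Then each overlap $\gamma_i\cap\gamma_j'$ has length less than $\kappa\min(|F_i|,|F_j'|)$. So $\gamma_i$ contains no inner $\gamma_j'$, and it is covered by two overlaps. This contradicts $|\gamma_i|\ge2\kappa|F_i|$. By symmetry the galleries have the same faces. They have the same order because only consecutive faces meet.
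\end{proof}

Mark the points at $1/4$ and $3/4$ on every edge. A \emph{matching} of a face $F$ is a pairing of its $2|F|$ marked points with two properties: all pairs are at the same distance $\delta\in[4\kappa|F|,|F|/2]$ along $\partial F$, and the two points of each edge reach their mates in opposite directions. Pairing antipodal points is an example.

Given a matching of every face, join mates by \emph{chords}. A \emph{wall} is a connected component $W$ of the resulting graph on the marked points. Its \emph{carrier} $N(W)$ is the union of the edges that it crosses and the faces containing them. A chord path without backtracking runs through a gallery. By Lemma \ref{lem:gallery}, $W$ has at most one chord in each face, crosses each edge at most once, and has a convex carrier. The edges crossed by $W$ form a cocycle modulo $2$, so $W$ divides the vertices into two sides. We identify walls that cross the same edges.

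A \emph{wall system} is the set $\cW$ of all $\Gamma$-translates of the walls given by a family of matchings that is invariant under a subgroup of finite index.

\begin{lem}\label{lem:cubulate}
For every wall system $\cW$, the group $\Gamma$ acts geometrically on a $\mathrm{CAT}(0)$ cube complex whose hyperplanes form a $\Gamma$-set isomorphic to $\cW$.
\end{lem}

\begin{proof}
Each edge is crossed by finitely many members of $\cW$. So there are finitely many orbits of walls, and the stabilizer of a wall acts cocompactly on its convex carrier. Since $\Gamma$ is hyperbolic, it acts cocompactly on Sageev's dual cube complex \cite{Sag,HrW}. The action is proper if the number of walls separating two vertices tends to infinity with their distance \cite{HrW}. It therefore suffices to show that every edge $e$ of a geodesic $\gamma$ is within bounded distance of an edge of $\gamma$ crossed by a wall that meets $\gamma$ only once.

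By Lemma \ref{lem:gallery}, each face meets $\gamma$ in a connected set. Call an arc $F\cap\gamma$ \emph{long} if its length is at least $3\kappa|F|$. Suppose the wall through a marked point $z\in\gamma$ meets $\gamma$ again, and let $F$ be the first face of the chord path to that point. By Lemma \ref{lem:gallery}, the arc $F\cap\gamma$ comes within $\kappa|F|$, along $\partial F$, of the mate of $z$. In particular it is long. So we are done if $e$ lies in no long arc.

Suppose that $e$ lies in a long arc $\alpha=F\cap\gamma$ with endpoint $v$. Let $e_0$ be an edge of $\alpha$ containing the point at distance $1.5\kappa|F|$ from $v$. Any other long arc overlaps $\alpha$ only within $\kappa|F|$ of its ends, so it does not contain $e_0$. Choose the marked point $z\in e_0$ whose mate in $F$ lies in the direction of $v$. That mate is at least $2.4\kappa|F|$ beyond $v$. Since $|\alpha|$ and $\delta$ are at most $|F|/2$, it is also at least $d(z,v)\ge1.4\kappa|F|$ short of the other end of $\alpha$. Hence the wall through $z$ meets $\gamma$ only once.
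\end{proof}

Antipodal matchings give a wall system, so $\Gamma$ is residually finite by Agol's theorem \cite{Ag}.

\subsection{Random walls}
Number the marked points of a face $F$ cyclically by $\bZ/2|F|\bZ$. Choose an odd integer $d$ uniformly from $[8\kappa|F|,\,2|F|-8\kappa|F|]$, and pair each even $i$ with $i+d$. We call this a \emph{random matching}. There are at least $(1-9\kappa)|F|$ choices of $d$, and each edge has one point of each parity. So the mate of a given point lies in $F\cap F'$ with probability at most
\[
\tau(F,F')=\frac{|F\cap F'|}{(1-9\kappa)|F|}.
\]
Hypothesis \eqref{eq:squares} says that $\sum_{F'\ne F}\tau(F,F')^2\le1$.

\begin{lem}\label{lem:wallmoments}
Give the faces independent random matchings. Let $W$ be the wall through a fixed marked point of a face $F_0$. Let $\phi$ be a nonnegative function on the faces within distance $R\ge1$ of $F_0$, and let $\phi(W)$ be its sum over the faces through which $W$ passes. Then for all integers $k\geq1$,
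\[
\bE\,\phi(W)^k\le\big(CkR^{3/2}\norm\phi_2\big)^k.
\]
Moreover, $\phi(W)$ depends only on the matchings within distance $R+C$ of $F_0$.
\end{lem}

\begin{proof}
Whether $W$ passes through a face depends only on the matchings along the unique gallery from $F_0$ to that face, if there is one. This gives the last assertion.

Fix $k-1$ faces in the support of $\phi$, and let $\cF$ consist of $F_0$ and the faces of the galleries leading to them. Then $\#\cF\le CkR$, and the matchings on $\cF$ decide whether $W$ passes through all $k-1$ faces. By induction on $k$, it suffices to bound the conditional expectation of $\phi(W)$, given these matchings, by $CkR^{3/2}\norm\phi_2$.

The faces of $\cF$ contribute at most $\#\cF\cdot\norm\phi_2$. Any other face of $W$ is reached by a chord path that starts at a marked point $z$ of a face of $\cF$ and runs through a gallery $F_1,\dots,F_n$ outside $\cF$, with $n\le CR$. There are at most $C\#\cF$ choices of $(z,F_1)$. For each of them, a given gallery is followed with conditional probability at most $\prod_{i<n}\tau(F_i,F_{i+1})$. For each $n$, the squares of these products sum to at most $1$. Different galleries from $F_1$ end at different faces, so the Cauchy--Schwarz inequality gives
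\[
\sum_n\ \sum_{F_2,\dots,F_n}\phi(F_n)\prod_{i<n}\tau(F_i,F_{i+1})\le(CR)^{1/2}\norm\phi_2.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:walls}
There is a constant $C$ with the following property. Let $m\geq1$, let $R$ be a sufficiently large integer, and let $f_1,\dots,f_m\in\bC[\Gamma]$ have nonnegative coefficients and be supported on $\{|g|\le R\}$. Then there is a wall system $\cW$ with
\[
\norm{\pi_\cW(f_i)}\le R^C\norm{f_i}_2\qquad(1\le i\le m).
\]
\end{prop}

\begin{proof}
We first reduce the problem to walls passing near $o$. Let $K$ be such that every vertex is within $K$ of $\Gamma o$. For a wall system $\cW$, let $\cW_0$ be the set of walls whose carrier comes within $K$ of $o$, and let $\Pi$ be the projection onto $\ell^2(\cW_0)$. For $W\in\cW$, choose $u(W)\in\Gamma$ with $u(W)o$ within $K$ of a vertex of $N(W)$ closest to $o$. The map $W\mapsto(u(W),u(W)^{-1}W)$ embeds $\cW$ in $\Gamma\times\cW_0$.

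Suppose $W'=gW$, and put $u=u(W)$, $v=u(W')$ and $s=v^{-1}gu$. Then $s$ maps $u^{-1}W$ to $v^{-1}W'$. By (H4), either
\begin{equation}\label{eq:cases}
|s|\le C\qquad\text{or}\qquad|v|+|s|+|u|\le|vsu^{-1}|+C.
\end{equation}
Let $f$ be one of the $f_i$. It follows that $\pi_\cW(f)$ is dominated entrywise by the operator on $\ell^2(\Gamma)\otimes\ell^2(\cW_0)$ with blocks
\[
(v,u)\longmapsto\sum_sf(vsu^{-1})\,\Pi\,\pi_\cW(s)\,\Pi,
\]
where $s$ runs over the elements satisfying \eqref{eq:cases}. Each of the boundedly many $s$ of the first kind contributes an operator of norm at most $\norm{\lambda(f)}$, which is controlled by (H1).

For the second kind, let $f_{v,u}(s)$ equal $f(vsu^{-1})$ when the second inequality in \eqref{eq:cases} holds, and $0$ otherwise. These functions do not depend on $\cW$. They are supported on $\{|s|\le R+C\}$, and at most $e^{CR}$ of them are nonzero. By hyperbolicity, each $g$ in the support of $f$ has at most $CR^2$ such factorizations, so $\sum_{v,u}\norm{f_{v,u}}_2^2\le CR^2\norm f_2^2$. The norm of a block matrix is at most the $\ell^2$-norm of the norms of its blocks. So it suffices to arrange that
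\[
\norm{\Pi\,\pi_\cW(\beta)\,\Pi}\le R^4\norm\beta_2\qquad\text{for each }\beta=f_{v,u}.
\]
By the Schur test, this holds provided that
\begin{equation}\label{eq:rows}
\sum_s\beta(s)\,\mathbf 1\big[d(gs^{\pm1}o,N(W))\le K\big]\le R^4\norm\beta_2
\end{equation}
for both signs, all $g\in\Gamma$, and all walls $W$ of the underlying matchings with $d(go,N(W))\le K$.

By residual finiteness, choose a normal subgroup $\Gamma_1$ of finite index whose nontrivial elements move every vertex by more than $10R$. Give representatives of the $\Gamma_1$-orbits of faces independent random matchings, and extend invariantly. For $g\in\Gamma_1\backslash\Gamma$, let $\mathcal B_g$ be the event that \eqref{eq:rows} fails at $g$ for some $\beta$, some sign and some $W$.

A wall without chords satisfies \eqref{eq:rows} trivially. Every other relevant wall passes through one of boundedly many marked points on faces near $go$. For such a wall, the left side of \eqref{eq:rows} is at most $\phi(W)$, where $\phi(F)$ is the sum of $\beta(s)$ over the $s$ with $d(gs^{\pm1}o,F)\le K$. We have $\norm\phi_2\le C\norm\beta_2$. The matchings within $R+C$ of $go$ are independent, so Lemma \ref{lem:wallmoments} applies. Markov's inequality with $k=R^2$ gives
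\[
\mathbb P(\mathcal B_g)\le m\,e^{CR}e^{-R^2}.
\]
Each $\mathcal B_g$ shares variables with at most $e^{CR}$ of the other events. By the Lov\'asz local lemma \cite{EL}, for large $R$ there is an outcome in which none of them occurs.
\end{proof}

\subsection{Strong convergence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A$ be a finite set of self-adjoint elements supported on $\{|g|\le R_0\}$, with $R_0\geq1$, and let $\varepsilon>0$. For large $n$, apply Proposition \ref{prop:walls} to the elements $|a^n|$, $a\in A$, with $R=nR_0$. Then apply Theorem \ref{thm:cube} to the cube complex of Lemma \ref{lem:cubulate} and the elements $a^n$. We obtain a finite $\Gamma$-set $X$ with $\#X\ge2$ and
\[
\norm{\pi_X^0(a)}^n\le(nR_0)^C\norm{a^n}_2+\varepsilon^n\le(nR_0)^C\norm{\lambda(a)}^n+\varepsilon^n\qquad(a\in A).
\]
For large $n$ this gives $\norm{\pi_X^0(a)}\le\norm{\lambda(a)}+2\varepsilon$.

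Let $A$ exhaust the elements $a^*a$, where $a$ has coefficients in $\mathbb Q(i)$, and let $\varepsilon\to0$. This yields finite $\Gamma$-sets $X_n$ with $\limsup_n\norm{\pi_{X_n}^0(a)}\le\norm{\lambda(a)}$ for all $a\in\bC[\Gamma]$. The limit of these norms along any nonprincipal ultrafilter therefore extends to a nonzero $C^*$-seminorm on $C_r^*(\Gamma)$. By \eqref{eq:T}, $\Gamma$ has no nontrivial finite normal subgroup. So $C_r^*(\Gamma)$ is simple by (H2), and the seminorm equals the reduced norm. Hence $\norm{\pi_{X_n}^0(a)}\to\norm{\lambda(a)}$.
\end{proof}

\section{Application to random groups, high powers and buildings}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
(1) Fix one of the relators. Let $N_j$ be the number of pairs consisting of a position in this cyclic word and a different position, in a relator or the inverse of a relator, at which the same word of length $j$ begins.

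A uniform cyclically reduced word is a uniform reduced word conditioned on an event whose probability is bounded below. For fixed $j$, the law of large numbers for the non-backtracking chain therefore gives
\[
\frac{N_j}{\ell^2}\longrightarrow\frac{2m}{2k(2k-1)^{j-1}}\qquad\text{in probability}.
\]

For $j\le\ell/4$ we also have $\bE N_j\le C\ell^2(2k-1)^{-j}$. Indeed, fix the two positions, rotate so that neither subword wraps around, and reveal the letters in order. Each letter of the later subword is then forced by an earlier letter. This includes subwords of opposite orientation, since a reduced word cannot overlap its own inverse.

Consequently, with probability tending to $1$, all pieces have length $O(\log\ell)$ and no relator is a proper power. The presentation is then $C'(\kappa)$ for any fixed $\kappa$, and the group is torsion-free \cite{LS}. An arc of length $L$ has $L-j+1$ subarcs of length $j$, and $L^2=L+2\sum_{j=2}^L(L-j+1)$. Hence a face $F$ labelled by our relator satisfies
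\[
\frac1{\ell^2}\sum_{F'\ne F}|F\cap F'|^2=\frac{N_1+2\sum_{j\ge2}N_j}{\ell^2}\longrightarrow\frac mk\Big(1+\frac2{2k-2}\Big)=\frac m{k-1}
\]
in probability, where the bound on $\bE N_j$ controls the tail of the sum. Since $m\le k-2$, we can fix $\kappa\leq1/10$ with $m/(k-1)<(1-9\kappa)^2$. The abelianization has rank at least $2$, so the group is not virtually cyclic, and Theorem \ref{thm:main} applies.

(2) Pass to roots, and merge relators whose roots are conjugate up to inversion. The relators then have the form $u_i^{nd_i}$, where the $u_i$ are cyclically reduced, are not proper powers, and are pairwise non-conjugate up to inversion. Distinct faces of the Cayley complex overlap in length at most $2\max_i|u_i|$, and each edge lies in at most $\sum_i|u_i|$ faces. So the left side of \eqref{eq:squares} is $O(|F|)$, and the conditions on the complex hold with $\kappa=1/10$ for large $n$.

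In a $C'(1/6)$ group, the centralizer of a nontrivial element of finite order is finite cyclic \cite{Tr}, which gives \eqref{eq:T}. For large $n$ the rational Euler characteristic $1-k+\sum_i(nd_i)^{-1}$ is negative, so the group is not virtually cyclic.

(3) The chambers of $I_{p,q}$ are right-angled hyperbolic $p$-gons, each edge lies in $q$ chambers, and two chambers meet in at most an edge \cite{Bou}. The left side of \eqref{eq:squares} equals $p(q-1)\le p(p-18)<(p-9)^2$. Thus Theorem \ref{thm:main} applies with $\kappa$ slightly larger than $1/p$.
\end{proof}

\appendix
\section{Summary of notation}\label{app}

\begin{center}
\begin{tabular}{|l|l|}
\hline
$G$, $\cC$, $\nu$ & the finite quotient $\Gamma/\Gamma_0$, the set of colors, and $\#\cC$\\
$\st(c)$ & $c$ and the colors that cross it\\
$r_0$ & the fixed scale at which colors reflect the cube complex\\
$r$ & the growing scale at which reads are distinct\\
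$X=V^\cC$, $\Theta$ & the states and the labels\\
$t_{c,\theta}$ & the permutation reading $x_c$ and translating outside $\st(c)$\\
$y_j(h)$, $s_j(h)$ & the read and the symbol of $h$ at level $j$\\
$P_c$, $M_c$ & the projection onto functions of $x_{\st(c)}$, and its approximation\\
$T_c$, $\pi$ & the random permutations, and the permutation representation\\
$T_c'$, $\pi'$ & their signed versions\\
$S_c$, $S(g)$ & the approximations to $T_c'$ and $\pi'(g)$\\
$Q_h$ & the projection $P_{[h]}-P_0$, transported to $o$\\
$\cW$, $N(W)$ & a wall system, and the carrier of a wall\\
\hline
\end{tabular}
\end{center}

\end{document}
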